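\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defini}[teo]{Definition}
\numberwithin{equation}{section}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\bG}{{\mathbf G}}
\newcommand{\bH}{{\mathbf H}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fg}{{\mathfrak g}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\title[Degrees of maximal special subvarieties]{Optimal and uniform estimates for the degrees of maximal special subvarieties}
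\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14G35, 11G18, 14Q20}
\keywords{Shimura varieties, special subvarieties, degrees, zero estimates}

\begin{document}

\begin{abstract}
Let $Z$ be an $m$-dimensional subvariety of an $n$-dimensional Shimura variety of neat level. We prove that a $k$-dimensional maximal special subvariety of $Z$ has degree at most $(2n)^{90m^2}(\deg Z)^{m-k+1}$, and that the exponent of $\deg Z$ is optimal. At level at least $3$, we deduce a polynomial bound that does not depend on the Shimura variety at all.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the quantitative side of the following theorem, formerly the Andr\'e--Oort conjecture.

\begin{teo}[\cite{PST}]
A subvariety $Z$ of a Shimura variety $S$ has finitely many maximal special subvarieties.
\end{teo}

Here, maximal means maximal for inclusion among the special subvarieties of $S$ that lie in $Z$. We measure subvarieties by their degree with respect to the Baily--Borel line bundle $L$, and we consider the following question.

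\vspace{0.2cm}
\textit{How large can the degree of a maximal special subvariety of $Z$ be in terms of $\deg Z$, and how does the answer depend on $S$?}
\vspace{0.2cm}

Daw, Javanpeykar and K\"uhne \cite[Theorem 1.3]{DJK} gave an effective bound for the maximal special subvarieties that are non-facteur, which means that they do not move in a family (see Section \ref{families}). For $S=Y(1)^n$, Binyamini \cite{Bin} bounded the degree of the union of the positive-dimensional weakly special subvarieties of $Z$ by $c(n)(\deg Z)^{16n^2}$. The strongest general result known to us is due to Binyamini and Daw \cite{BD}: every weakly optimal subvariety of $Z$, and hence every maximal special subvariety, has degree at most $f_S(\deg Z)$ for some polynomial $f_S$. This polynomial is not specified, and it depends on equations for $S$ and for its canonical connection. Related effective results can be found in \cite{BU,PS,Urb}.

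We determine the correct exponent and make the constant explicit.

\begin{teo}\label{main}
Let $S$ be a Shimura variety of dimension $n$ and neat level, let $Z$ be a subvariety of $S$ of dimension $m$, and let $1\leq k\leq m$. Then every maximal special subvariety $V$ of $Z$ of dimension $k$, and more generally every maximal weakly special subvariety of $Z$ of dimension $k$, satisfies
\[
\deg V\leq (2n)^{90m^2}(\deg Z)^{m-k+1}.
\]
The same bound holds for the sum of the degrees of all non-facteur maximal special subvarieties of $Z$ of dimension $k$.
\end{teo}

The exponent $m-k+1$ is optimal for every $m$ and $k$, even for a single non-facteur $V$ (Proposition \ref{sharp}). The constant involves neither the group nor the level. If the level is not neat, the theorem holds with a constant depending only on the dimension of the group (Corollary \ref{anylevel}).

In the presence of a level structure (see Section \ref{level}), the dependence on $n$ can be removed too.

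\begin{teo}\label{absolute}
Let $Z$ be a subvariety of dimension $m\geq1$ of any Shimura variety of level $\ell\geq3$. Then every maximal weakly special subvariety of $Z$ has degree at most
\[
(6\deg Z)^{200m^2}.
\]
The same bound holds for the sum of the degrees of all non-facteur maximal special subvarieties of $Z$.
\end{teo}

At such levels, therefore, the constant $c(\dim Z,\deg Z)$ of \cite{DJK} can be taken to be one explicit function for all Shimura varieties at once. We do not know whether the optimal exponent can be combined with a constant depending only on $m$. We have not tried to optimize the numerical constants.

Theorem \ref{main} comes from an inequality of B\'ezout type. By a modular form of weight $\delta$, we mean a section of $L^\delta$ on the Baily--Borel compactification. For a closed subset $Y$ of $S$ with irreducible components $Y_i$, we write $\deg_\delta Y=\sum_i\delta^{\dim Y_i}\deg Y_i$.

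\begin{teo}\label{bezout}
Let $S$ be a connected Shimura variety of dimension $n$ and neat level. Let $Z\subseteq S$ be the common zero locus, possibly reducible, of a set of modular forms of weight $\delta\geq1$, and let $m=\dim Z$. Then every maximal weakly special subvariety $V$ of $Z$ satisfies
\[
\deg_\delta V\leq(2n)^{85m^2}\deg_\delta Z.
\]
The same bound holds for $\sum_V\deg_\delta V$, where $V$ runs over the non-facteur maximal special subvarieties of $Z$.
\end{teo}

This determines, up to constants, the least weight of a non-zero modular form vanishing on a given special subvariety (Corollary \ref{weight}). The method also gives the optimal exponent in the generality of the degree bound of Binyamini and Daw.

\begin{teo}\label{optimal}
Let $S$ and $Z$ be as in Theorem \ref{main}. Every weakly optimal subvariety $V$ of $Z$ of dimension $k$ satisfies $\deg V\leq c(n)(\deg Z)^{m-k+1}$, where $c(n)$ is effectively computable and depends only on $n$.
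\end{teo}

As in \cite{Bin,BD}, we replace special subvarieties by solutions of a differential equation, and we return to special subvarieties by functional transcendence. We use a third order equation for curves, which generalizes the Schwarzian equation. Its restriction to $Z$ lives on a space of dimension $3m$, and this is why the constant in Theorem \ref{main} is polynomial in $n$.

The multiplicity estimates used in \cite{Bin,BD} require a number of derivatives that grows with $\deg Z$. We instead produce reduced equations from multiplier ideals, by Siu's global generation argument (see \cite[Section 9.4]{Laz}), and differentiate them once. Differentiating a well-chosen equation is an idea from Nesterenko's zero estimates \cite{Nes}. The stabilization argument of Lemma \ref{hull} is adapted from Philippon \cite{Phi} and from Amoroso and Viada \cite{AV}, who proved an analogue of Theorem \ref{bezout} for algebraic tori. A descent by tangency to a geodesic vector field also appears in recent work of Hu and Zhang \cite{HZ} on non-arithmetic ball quotients. For Theorem \ref{absolute}, we show in addition that the weakly special closure of $Z$ has dimension at most $18(\deg Z)^2$.

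\section{Preliminaries}

All varieties are complex. Subvarieties are closed and irreducible.

\subsection{Degrees}
Let $P$ be a projective variety, $P^\circ$ an open subset, and $M$ a nef line bundle on $P$. For a subvariety $Y$ of $P^\circ$, we put $\deg_MY=M^{\dim Y}\cdot\ov Y$. We extend $\deg_M$ additively to finite lists of subvarieties and, via their irreducible components, to closed subsets. A \emph{cut} replaces a member $Y$ of a list by the irreducible components of $Y\cap\{\sigma=0\}$, where $\sigma\in H^0(P,M)$ does not vanish identically on $Y$.

\begin{lem}\label{cut}
A cut does not increase $\deg_M$. In particular, if $\Sigma$ is the common zero locus on a subvariety $Y$ of some sections of $M$, then $\deg_M\Sigma\leq\deg_MY$.
\end{lem}

\begin{proof}
If $\dim Y>0$, the divisor of $\sigma$ on $\ov Y$ has degree $\deg_MY$, and each of its components has non-negative degree. For the second claim, start from $Y$ and cut by the given sections until all members lie in $\Sigma$. The final list contains every component of $\Sigma$.
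\end{proof}

\subsection{Multiplier ideals}\label{multiplier}
Suppose that $P$ is smooth of dimension $p$ and that $M$ is nef and big. Let $\fa$ and $\fb$ be non-zero ideal sheaves such that $\fa\otimes M^q$ and $\fb\otimes M$ are globally generated, and let $\lambda>0$ be rational. Nadel's vanishing theorem \cite[Section 9.4]{Laz} and Skoda's theorem \cite[Theorem 9.6.21]{Laz} give, respectively,
\[
H^1(P,K_P\otimes M^c\otimes\cJ(\fa^\lambda\fb^p))=0\ \text{ for }c>\lambda q+p,
\qquad
\cJ(\fa^\lambda\fb^p)\subseteq\fb\cdot\cJ(\fa^\lambda).
\]

\subsection{Levels}\label{level}
Let $\bG$ be a semisimple $\QQ$-group of adjoint type. An arithmetic subgroup $\Gamma$ of $\bG(\QQ)$ has \emph{level $\ell$} if it preserves a lattice $\Lambda$ in some faithful rational representation of $\bG$ and acts trivially on $\Lambda/\ell\Lambda$. If $\ell\geq3$, then $\Gamma$ is neat. An example is the image in the adjoint group of the principal congruence subgroup of ${\rm Sp}_{2g}(\ZZ)$ of level $\ell$.

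\section{Shimura varieties}

Our statements concern one connected component of a Shimura variety, and they are unaffected by passing to the adjoint group. We therefore take $S=\Gamma\backslash X$, where $X$ is a connected component of a Shimura datum with adjoint group $\bG$, and $\Gamma\subset\bG(\QQ)^+$ is arithmetic. Except in Corollary \ref{anylevel}, $\Gamma$ is neat. We write $\pi:X\to S$ for the quotient map, and we put
\[
n=\dim S,\qquad \nu=2n,\qquad a=n^2+n+3.
\]

\subsection{The Baily--Borel line bundle}
Let $S^*$ be the Baily--Borel compactification. Let $\tau:\ov S\to S^*$ be a smooth projective toroidal compactification whose boundary $D$ has simple normal crossings. The ample line bundle $L$ on $S^*$ satisfies $\tau^*L=K_{\ov S}(D)$ \cite[Proposition 3.4]{Mum}. We write $L$ for $\tau^*L$ as well, and $\deg$ for $\deg_L$. The degree of a subvariety of $S$ is a positive integer.

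\begin{lem}\label{separate}
For $b\geq a-1$, the line bundle $L^b$ is globally generated and separates the points of $S^*$. A subvariety $Z$ of $S$ of dimension $m$ is the common zero locus of modular forms of weight $a^{m+1}\deg Z$.
\end{lem}

\begin{proof}
We use Fujino's version of the Angehrn--Siu theorem \cite[Theorems 1.1 and 1.2]{Fuj}. It states that a line bundle numerically equivalent to $K+\Delta+A$ on an $n$-dimensional projective log canonical pair, with $A$ ample, is globally generated and separates points, provided that $A^j\cdot Y>c^j$ for all subvarieties $Y$ of dimension $j\geq1$, where $c\geq\sum_{j=1}^n2^{1/j}j$. The pair $(S^*,\tau_*D)$ is log canonical, with log canonical class $L$. So we may take $A=(b-1)L$ and $c=n(n+1)$.

In particular, $L^a$ defines an injective morphism from $S^*$ to a projective space. The image of $\ov Z$ has degree $a^m\deg Z$, and so it is an intersection of hypersurfaces of that degree.
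\end{proof}

\subsection{The compact dual}\label{dual}
Let $\check X$ be the compact dual of $X$, let $\cG$ be the identity component of its automorphism group, and let $\fg$ be the Lie algebra of $\cG$, viewed as a space of vector fields. We recall some standard facts (see \cite[Chapter II]{Sat}).

Harish-Chandra coordinates centred at a point $o\in X$ identify a Zariski open subset of $\check X$ containing $X$ with a vector space $\fp$, and $o$ with $0$. We have $\fg=\fg_{-1}\oplus\fg_0\oplus\fg_1$, where the summands consist of constant, linear and homogeneous quadratic vector fields. All constant fields occur, $\fg_0$ contains the Euler field $\varepsilon$, and $\fg_1$ is abelian of dimension $n$. Hence an element of $\fg$ is determined by its $2$-jet at $o$, and
\[
N:=\dim\fg\leq n^2+2n.
\]
The stabilizer of $o$ is $\exp(\fg_1)\cG_0$, where $\cG_0$ acts linearly on $\fp$ with finitely many orbits. A totally geodesic complex submanifold of $X$ through $o$ is an open subset of a linear subspace of $\fp$, and a product decomposition of it corresponds to a direct sum decomposition of that subspace.

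\subsection{Automorphic vector bundles}\label{bundles}
A $\bG_\CC$-equivariant vector bundle on $\check X$ defines a vector bundle on $S$, which has a canonical extension to $\ov S$ \cite{Mum}. This extension is an exact tensor functor. It sends the tangent bundle to $T_{\ov S}(-\log D)$, and it agrees with Deligne's extension on flat bundles (see \cite[Proposition 3.4]{Mum} and \cite[Theorem 4.2]{Har}).

We apply this to the flat bundle $E=\Gamma\backslash(X\times\fg)$, whose flat sections are local vector fields on $S$. Its extension $\ov E$ has trivial determinant and a logarithmic connection $\nabla$. Evaluation of vector fields extends to a morphism $\ov E\to T_{\ov S}(-\log D)$.

The invariant metrics on automorphic line bundles are good in the sense of \cite{Mum}. Therefore, intersection numbers of their extensions with $\ov Y$, for $Y\subseteq S$, are integrals of Chern forms over $Y$. In particular, $\deg Y=\int_Y\omega_X^{\dim Y}$, where $\omega_X$ is the Chern form of the canonical bundle of $X$. Since $X$ has non-positive holomorphic bisectional curvature, every totally geodesic Hermitian subdomain $X'$ satisfies
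\begin{equation}\label{curv}
\omega_X|_{X'}\geq\omega_{X'}.
\end{equation}

\subsection{Weakly special subvarieties and their families}\label{families}
By a \emph{subdatum} $(\bH,X_\bH)$, we mean a connected component $X_\bH\subseteq X$ of a Shimura subdatum, together with its generic Mumford--Tate group $\bH$. The stabilizer of $X_\bH$ in $\Gamma$ normalizes $\bH$. Being neat, it acts through a neat arithmetic subgroup $\Gamma_\bH$ of $\bH^\ad(\QQ)^+$. A \emph{splitting} is a decomposition $\bH^\ad=\bH_1\times\bH_2$ over $\QQ$, where trivial factors are allowed. It gives $X_\bH=X_1\times X_2$ and morphisms
\[
S\xleftarrow{\ \iota\ }S_\bH=\Gamma_\bH\backslash X_\bH\xrightarrow{\ \varphi\ }S_2=\Gamma_2\backslash X_2,
\]
where $\Gamma_2$ is the image of $\Gamma_\bH$ in $\bH_2$. The morphism $\varphi$ is smooth with fibres $\Gamma_1\backslash X_1$, where $\Gamma_1=\Gamma_\bH\cap\bH_1$. The morphism $\iota$ is finite and unramified. It identifies no Hodge generic point of $S_\bH$ with another point: if $x\in X_\bH$ is Hodge generic and $\gamma x\in X_\bH$, then $\gamma\bH\gamma^{-1}\subseteq\bH$, and so $\gamma$ stabilizes $X_\bH$.

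The \emph{special} subvarieties of $S$ are the $\iota(S_\bH)$, and the \emph{weakly special} subvarieties are the $\iota(\varphi^{-1}(b))$. A special subvariety is \emph{non-facteur} \cite{Ull,DJK} if it is not of the latter form for any splitting with $\dim X_2>0$. A weakly special subvariety containing a special point is special. Hence a maximal special subvariety of $Z$ is a maximal weakly special subvariety of $Z$.

We write $\langle V\rangle$ for the smallest weakly special subvariety containing a subvariety $V$, and we call $\dim\langle V\rangle-\dim V$ the \emph{defect} of $V$. A subvariety $V$ of $Z$ is \emph{weakly optimal} if every strictly larger subvariety of $Z$ has strictly larger defect. It is then a component of $Z\cap\langle V\rangle$.

A \emph{family} $\cV$ consists of a subdatum, a splitting, and a subvariety $B$ of $S_2$. Its \emph{members} are the $\iota(\varphi^{-1}(b))$ with $b\in B$, and its \emph{support} is the subvariety $|\cV|=\iota(\varphi^{-1}(B))$. We let $\Theta(\cV)\subseteq T_S$ denote the image of the restriction of $\ker d\varphi$ to $\varphi^{-1}(B)$. It is Zariski closed, because $T_{S_\bH}\to T_S$ is finite.

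We call $\cV$ a family \emph{in $Z$} if $|\cV|\subseteq Z$. There are countably many subdata and splittings, and for each of them the set of $b$ with $\iota(\varphi^{-1}(b))\subseteq Z$ is Zariski closed. So the weakly special subvarieties contained in $Z$ are the members of countably many families in $Z$.

\begin{lem}\label{tangent}
If $\Theta(\cV)\subseteq\Theta(\cV')$, then every member of $\cV$ lies in a member of $\cV'$.
\end{lem}

\begin{proof}
Let $X_1\times\{x_2\}$ uniformize a member of $\cV$. Its tangent bundle is a connected manifold, covered by the countably many analytic sets $\gamma(T_{X_1'}\times\wt B')$, where $\gamma\in\Gamma$ and $\wt B'$ is the preimage of $B'$ in $X_2'$. It therefore lies in one of them. For that $\gamma$, the projection of $\gamma^{-1}(X_1\times\{x_2\})$ to $X_2'$ takes values in $\wt B'$ and has zero differential.
\end{proof}

\begin{lem}\label{fibre}
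Let $Y$ be a subvariety of $S_\bH$ and let $V$ be an irreducible component of a fibre of $\varphi|_Y$. Then $\deg\iota(V)\leq a^{\dim Y}\deg\iota(Y)$.
\end{lem}

\begin{proof}
Let $(\bH',X_{\bH'})$ be the smallest subdatum containing an irreducible component $\wt Y$ of the preimage of $Y$ in $X_\bH$. The projection $X_{\bH'}\to X_2$ is induced by a homomorphism $\bH'\to\bH_2$, so its fibres are those of a splitting of $X_{\bH'}$. Replacing $Y$ by the image of $\wt Y$ in $S_{\bH'}$, we may assume that $Y$ is Hodge generic in $S_\bH$. Then $Y\to\iota(Y)$ is birational.

By Lemma \ref{separate} for $S_2$, the point $\varphi(V)$ is cut out by modular forms of weight $a$ on $S_2$. Hence there is a chain $Y=Y_0\supsetneq Y_1\supsetneq\dots\supsetneq Y_j=V$ in which $Y_{i+1}$ is a component of the divisor on $Y_i$ of the pullback of such a form. With $d_i=\dim Y_i$, the nefness of $\iota^*L$ and (\ref{curv}) give
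\[
\int_{Y_{i+1}}\omega_X^{d_i-1}\leq a\int_{Y_i}\varphi^*\omega_{X_2}\wedge\omega_X^{d_i-1}\leq a\int_{Y_i}\omega_X^{d_i}.\qedhere
\]
\end{proof}

\subsection{Functional transcendence}
Let $A$ be an irreducible germ of an analytic subset of $X$. Let $A^{\rm Zar}$ and $\pi(A)^{\rm Zar}$ denote Zariski closures in $\check X$ and $S$. We use the following two theorems.
\begin{itemize}
\item \emph{Ax--Lindemann} \cite{KUY}. If $\dim A=\dim A^{\rm Zar}$, then $\pi(A)^{\rm Zar}$ is weakly special.
\item \emph{Ax--Schanuel} \cite[Theorem 1.1]{MPT}. We have
\[
\dim A^{\rm Zar}+\dim\pi(A)^{\rm Zar}\geq\dim A+\dim\langle\pi(A)^{\rm Zar}\rangle.
\]
\end{itemize}
The second is needed only for Theorem \ref{optimal}.

\section{Equations of small weight}\label{equations}

Theorems \ref{main}, \ref{bezout} and \ref{optimal} are trivial when $n\leq1$ or $m=0$. In Sections \ref{equations}--\ref{proofmain} we assume that $n\geq2$, so that $a\leq\nu^2$ and $N\leq2n^2$.

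\subsection{Reduced equations}
Fix integers $r\geq0$ and $\delta\geq a$, and put
\[
P=\ov S\times\PP^r,\qquad P^\circ=S\times\PP^r,\qquad M=L^\delta\boxtimes\cO(1),\qquad p=n+r.
\]
The line bundle $M$ is big and globally generated. If $Y$ is a subvariety of $P^\circ$ with image $Y'$ in $S$, then the binomial expansion and the projection formula give
\begin{equation}\label{proj}
\deg_\delta Y'\leq\deg_MY,\qquad\deg_M(Y'\times\PP^r)\leq2^{\dim Y'+r}\deg_\delta Y'.
\end{equation}
We say that a subvariety of $P^\circ$ is \emph{$q$-defined} if it is an irreducible component of the common zero locus of some sections of $M^q$. By Lemma \ref{separate}, a point is $q$-defined for every $q\geq1$.

\begin{lem}\label{reduced}
Let $T$ be $q$-defined and let $c\geq4pq$. Then the sections of $M^c$ vanishing on $T$ generate the ideal of $T$ at a general point of $T$.
\end{lem}

\begin{proof}
We may assume that $T\neq P^\circ$. Let $\fa$ be the ideal sheaf generated by the given sections of $M^q$, and let $\lambda\leq p$ be its log canonical threshold at the generic point of $T$.

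Near that point, $\cJ(\fa^\lambda)$ is the ideal of $T$. Indeed, take a log resolution on which $\fa$ becomes $\cO(-G)$, and let $K$ be the relative canonical divisor. The coefficients of $K-\lfloor\lambda G\rfloor$ are at least $-1$. The value $-1$ is attained, and only by divisors lying over $T$.

Let $y$ be a general point of $T$, and let $\fb$ be generated by the sections of $M$ vanishing at $y$. The zero locus of $\fb$ is $\{y\}$ by Lemma \ref{separate}. Hence $\cJ(\fa^\lambda)/\cJ(\fa^\lambda\fb^p)$ is supported at $y$, and by Skoda's theorem it surjects onto $\cJ(\fa^\lambda)/{\mathfrak m}_y\cJ(\fa^\lambda)$. By Nadel's theorem and Nakayama's lemma, $K_P\otimes M^{pq+p+1}\otimes\cJ(\fa^\lambda)$ is generated at $y$ by global sections.

Finally, $M\otimes K_P^{-1}=L^{\delta-1}(D)\boxtimes\cO(r+2)$ and $M$ both have sections that do not vanish at $y$. Since $pq+p+2\leq c$, the lemma follows.
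\end{proof}

The subvarieties produced by successive cuts need not be $q$-defined for small $q$. The next lemma provides a substitute.

\begin{lem}\label{hull}
Let $Y$ be a subvariety of a closed subset $Y_0$ of $P^\circ$. Suppose that, on some open set meeting $Y$, the set $Y_0$ is the common zero locus of sections of $M^{q_0}$. Let $C$ be a positive integer. Then there exist $q=C^jq_0$, with $0\leq j\leq\dim Y_0$, and a $q$-defined subvariety $T$, with $Y\subseteq T\subseteq Y_0$, such that every section of $M^{Cq}$ vanishing on $Y$ vanishes on $T$.
\end{lem}

\begin{proof}
Let $\Sigma_j$ be the common zero locus of all sections of $M^{C^jq_0}$ vanishing on $Y$. These sets decrease with $j$, and their components containing $Y$ lie in $Y_0$. Let $d_j$ be the largest dimension of such a component of $\Sigma_j$. Then $\dim Y_0\geq d_0\geq d_1\geq\dots\geq0$, so $d_j=d_{j+1}$ for some $j\leq\dim Y_0$. Take for $T$ a component of $\Sigma_{j+1}$ of this dimension containing $Y$. It is also a component of $\Sigma_j$.
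\end{proof}

\subsection{Charts}

\begin{defini}
A chart of weight $e$ consists of a section $F\in H^0(\ov S,L^e)$ vanishing on $D$ and \'etale coordinates $x_1,\dots,x_n$ on $U=\{F\neq0\}\subseteq S$, with dual vector fields $\partial_1,\dots,\partial_n$, such that
\[
Fx_i\in H^0(\ov S,L^e),\qquad F\partial_i\in H^0(\ov S,T_{\ov S}(-\log D)\otimes L^e).
\]
It is adapted to a subvariety $W$ of dimension $w$ if $W$ meets $U$ and $x_{w+1},\dots,x_n$ vanish on $W\cap U$.
\end{defini}

In the adapted case, $W\cap U$ is a connected component of the smooth locus $\{x_{w+1}=\dots=x_n=0\}$. Multiplying $F$ by a non-zero modular form gives another chart.

\begin{lem}\label{chart}
Let $Z\subseteq S$ be the common zero locus of modular forms of weight $\delta\geq a$, let $m=\dim Z$, and let $Z'$ be a subvariety of $Z$. Then there exist a subvariety $W$ with $Z'\subseteq W\subseteq Z$, and a chart of weight $\nu^{3m+3}\delta$ adapted to $W$, such that $U$ meets $Z'$.
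\end{lem}

\begin{proof}
Apply Lemma \ref{hull} to $Z'\subseteq Z$ with $r=0$, $q_0=1$ and $C=\nu^3$. We obtain a divisor $q$ of $\nu^{3m}$ and a $q$-defined subvariety $W$, of dimension $w$, say. Let $y$ be a general point of $W$ and put $b=4nq\delta$.

By Lemma \ref{reduced}, applied to $W$ and to $\{y\}$, there are modular forms $f_1,\dots,f_n$ of weight $b$ that vanish at $y$ with independent differentials, such that $f_{w+1},\dots,f_n$ vanish on $W$. Choose $f_0$ of weight $b$ with $f_0(y)\neq0$, and put $x_i=f_i/f_0$. Then $\theta_i=f_0^2dx_i$ is a global section of $\Omega^1_{\ov S}\otimes L^{2b}$. Hence $\theta=\theta_1\wedge\dots\wedge\theta_n$ is a section of $L^{2nb+1}$ vanishing on $D$. Under the isomorphism $T_{\ov S}(-\log D)\otimes L\cong\Omega^{n-1}_{\ov S}(\log D)$, the twisted vector field $\theta\partial_i$ corresponds to $\pm f_0^2\bigwedge_{j\neq i}\theta_j$, which is regular. Therefore $F=f_0\theta$ gives a chart of weight $(2n+1)b+1$ adapted to $W$.

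We have $Cq\delta=2n^2b\geq(2n+1)b+1+a$. Multiplying $F$ by a form that does not vanish at $y$, we may therefore assume that $F$ has weight $Cq\delta$. As $F$ does not vanish on $W$, it does not vanish on $Z'$. A power of $F$ has the required weight.
\end{proof}

Fix a chart of weight $e$ and an integer $r\geq0$. We let $R_b$ denote the space of functions on $U\times\CC^r$ that are polynomials of degree at most $b$ on $\CC^r$ with coefficients in $F^{-b}H^0(\ov S,L^{eb})$. These are the sections of $(L^e\boxtimes\cO(1))^b$, written in a trivialization. We have
\begin{equation}\label{filtration}
R_b\subseteq R_{b+1},\qquad R_bR_{b'}\subseteq R_{b+b'},\qquad\partial_iR_b\subseteq R_{b+2},
\end{equation}
and the partial derivatives on $\CC^r$ preserve $R_b$. For the last inclusion, note that, for $f$ of weight $eb$, the form $F^{b+1}d(f/F^b)$ is a global section of $\Omega^1_{\ov S}\otimes L^{e(b+1)}$, and contract it with $F\partial_i$.

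\begin{lem}\label{frame}
Let $s\in U$. There exist a function $\mu\in R_{8N}$ on $U$ with $\mu(s)\neq0$, and regular linear coordinates $z_1,\dots,z_N$ on the fibres of $E$ over $U_\mu=\{\mu\neq0\}$, such that the following hold for all local flat sections $h$ of $E$.
\begin{enumerate}
\item For $|\alpha|\leq3$, the derivative $\partial^\alpha(hx_i)$ is given by a fixed linear form in the $z_l(h)$ with coefficients in $R_{8N}$.
\item Each $\mu\,\partial_j(z_i(h))$ is given by a fixed linear form in the $z_l(h)$ with coefficients in $R_{8N+2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $E^\vee_b=F^{-b}H^0(\ov S,\ov E^\vee\otimes L^{eb})$. As in (\ref{filtration}), $\nabla_{\partial_j}$ maps $E^\vee_b$ into $E^\vee_{b+2}$, because $F\partial_j$ is logarithmic. By Section \ref{bundles}, the functional $h\mapsto hx_i$, which is the image of $dx_i$, lies in $E^\vee_2$. So the functionals $h\mapsto\partial^\alpha(hx_i)$ with $|\alpha|\leq3$ lie in $E_8^\vee$. Since $\det\ov E$ is trivial, the determinant of any $N$ of them lies in $R_{8N}$.

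By Section \ref{dual}, we can choose among those with $|\alpha|\leq2$ a basis $\eta_1,\dots,\eta_N$ at $s$. Let $\mu$ be its determinant and put $z_l=\eta_l/\mu$. Then (1) is Cramer's rule. Statement (2) follows from (1) and the identity $\mu\,\partial_j(z_i(h))=\partial_j(\eta_i(h))-z_i(h)\partial_j\mu$.
\end{proof}

\section{The differential equation of a line}

A \emph{line} in $\check X$ is a parametrized curve $t\mapsto g(tu)$, with $g\in\cG$ and $u\in\fp$, or a germ of such a curve. Constant curves are allowed. The set of lines is independent of $o$, and it is stable under $\cG$ and under translations in $t$. A line in $S$ is the image of a germ of a line in $X$.

\begin{lem}\label{lines}
Choose any local holomorphic coordinates near a point $o\in X$, and use them to view vector fields as $\CC^n$-valued functions.
\begin{enumerate}
\item Vectors $y_1,y_2,y_3\in\CC^n$ are the first three derivatives of a line at $o$ if and only if there exists $h\in\fg$ such that, at $o$,
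\begin{equation}\label{system}
\begin{gathered}
h=0,\qquad Dh={\rm id},\qquad D^2h(y_1,y_1)=y_2,\\
D^3h(y_1,y_1,y_1)+3D^2h(y_1,y_2)=2y_3.
\end{gathered}
\end{equation}
\item The $2$-jet of a line determines its $3$-jet.
\item A holomorphic map from a disc to $X$ whose $3$-jet at every time is the $3$-jet of a line is itself a line.
\end{enumerate}
\end{lem}

The point of (1) is that (\ref{system}) is a \emph{linear} system for $(h,y_3)$.

\begin{proof}
By the description of the stabilizer of $o$, the lines starting at $o$ are the curves $\gamma(t)=\exp(v)(tu)$ with $v\in\fg_1$ and $u\in\fp$. In Harish-Chandra coordinates, view $v$ as a symmetric bilinear map. Its flow at time one is $z\mapsto z+v(z,z)+v(z,v(z,z))+\cdots$, so
\[
\gamma(t)=tu+t^2v(u,u)+t^3v(u,v(u,u))+\cdots.
\]

(1) Comparing $2$-jets gives $\exp(v)_*\varepsilon=\varepsilon+v$. Hence $t\gamma'(t)=h(\gamma(t))$ with $h=\varepsilon+v$. The fields $\varepsilon+v$ are exactly the elements of $\fg$ satisfying the first two equations in (\ref{system}). Differentiating $t\gamma'=h(\gamma)$ two and three times at $t=0$, in any coordinates, gives the other two. Conversely, these two equations determine $y_2$ and $y_3$ from $h$ and $y_1$, so every solution comes from a line.

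(2) For $v,v'\in\fg_1$, the relation $[v,v']=0$ reads $v(u,v'(u,u))=v'(u,v(u,u))$. If $v(u,u)=v'(u,u)$, it follows that $v(u,v(u,u))=v'(u,v'(u,u))$.

(3) The $2$-jets of lines form finitely many $\cG$-orbits, since $\cG_0$ has finitely many orbits on $\fp$. So, on some smaller disc, the $2$-jets of the given map lie in a single orbit $O$. The $2$-jets of a line stay in one orbit, because a line is an orbit of a one-parameter subgroup. By (2), their velocities define a $\cG$-invariant, hence holomorphic, vector field on $O$. The $2$-jets of the given map form an integral curve of this field. The map therefore agrees with a line on an open set, and hence everywhere.
\end{proof}

\section{A criterion for cutting}

Let $W$ be a subvariety of $S$ of dimension $w\leq m$, with an adapted chart of weight $e\geq a$. We take $r=2w$ and $M=L^e\boxtimes\cO(1)$, and we identify subvarieties of $U\times\CC^{2w}$ with their closures in $P^\circ$. The variety
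\[
J=(W\cap U)\times\CC^w\times\CC^w
\]
is the space of $2$-jets $(s,y_1,y_2)$ of curves in $W\cap U$, in the coordinates $x_1,\dots,x_w$. A \emph{lifted line} is the germ of a curve in $J$ formed by the $2$-jets of a line contained in $W\cap U$. We call a subvariety of $J$ \emph{ruled} if its general point lies on a lifted line.

\begin{prop}\label{criterion}
Let $Y$ be a subvariety of $J$ and put $Q=\nu^{6(3m+1)}$. Then either
\begin{enumerate}
\item $Y$ is contained in a ruled subvariety of $J$, or
\item some $g\in R_Q$ vanishes on every lifted line contained in $Y$, but not on $Y$.
\end{enumerate}
\end{prop}

\begin{proof}
Near any point of $J$, the variety $W\times\PP^{2w}$ is cut out by $x_{w+1},\dots,x_n\in R_1$. Lemma \ref{hull}, with $q_0=1$ and $C=\nu^6$, gives $q\leq\nu^{18m}$ and a $q$-defined subvariety $T$ with $Y\subseteq T\subseteq J$. Suppose that $T$ is not ruled. It suffices to find $g\in R_{Cq}$ that vanishes on every lifted line in $T$ but not on $T$, because such a function cannot vanish on $Y$.

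Apply Lemma \ref{frame} at a point of the image of $T$ in $U$. Over $U_\mu$, we regard (\ref{system}) as a linear system in the unknowns $z_1,\dots,z_N$ and $y_3\in\CC^w$, where $\CC^w=\CC^w\times\{0\}\subseteq\CC^n$. Its augmented matrix has at most $N+n+1$ columns, and its entries lie in $R_{8N+3}$. All its minors therefore lie in $R_\kappa$, where
\[
\kappa=(N+n+1)(8N+3)\leq51n^4.
\]
Since $n\geq2$, we have
\begin{equation}\label{count}
8N+2\kappa+12nq+3\leq64n^6q=Cq.
\end{equation}
Let $\rho$ be the generic rank on $T$ of the matrix of coefficients.

Suppose first that some $(\rho+1)$-minor $\Delta'$ of the augmented matrix does not vanish on $T$. At a point of a lifted line in $T$ with $\mu\neq0$, the system is solvable by Lemma \ref{lines} (1), so the augmented matrix has rank at most $\rho$. Hence $g=\mu\Delta'$ is as required.

Otherwise, choose a $\rho$-minor $\Delta$ of the matrix of coefficients that does not vanish on $T$. On $T^\circ=T\cap\{\mu\Delta\neq0\}$, Cramer's rule gives a solution with $y_3=\beta/\Delta$, where $\beta$ has entries in $R_\kappa$. Consider the vector field
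\[
\xi=\sum_{i=1}^w\Big(\Delta y_{1,i}\,\partial_i+\Delta y_{2,i}\frac{\partial}{\partial y_{1,i}}+\beta_i\frac{\partial}{\partial y_{2,i}}\Big)
\]
on $U\times\CC^{2w}$. By Lemma \ref{lines} (1) and (2), the velocity of a lifted line at a point of $T^\circ$ is $\xi/\Delta$. If $\xi$ were tangent to $T$ at its general points, then the integral curves of $\xi/\Delta$ through these points would be lifted lines by Lemma \ref{lines} (3), and $T$ would be ruled.

So, by Lemma \ref{reduced} with $p\leq3n$, there exists $f\in R_{12nq}$ such that $f$ vanishes on $T$ and $\xi f$ does not. The function $g=\mu\Delta\cdot\xi f$ vanishes on every lifted line in $T$, but not on $T$. It lies in $R_{Cq}$ by (\ref{filtration}) and (\ref{count}).
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{bezout}}\label{proofmain}

We first combine the preceding results in a cutting procedure.

\begin{prop}\label{cover}
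Let $Z$, $\delta$ and $m\geq1$ be as in Theorem \ref{bezout}. There exist finitely many subvarieties $Z_i$ of $Z$ such that
\[
\sum_i\deg_\delta Z_i\leq\nu^{82m^2}\deg_\delta Z
\]
and the following holds. For every family $\cV$ in $Z$, there exist an index $i$ and a family $\cV'$ in $Z$ with $|\cV|\subseteq Z_i\subseteq|\cV'|$ and $\Theta(\cV)\subseteq\Theta(\cV')$.
\end{prop}

\begin{proof}
\emph{Step 1: cutting in $S$.} The set $Z$ is also cut out by forms of weight $a\delta$. Put $e=\nu^{3m+3}a\delta\leq\nu^{3m+5}\delta$. Start with the list of components of $Z$. For each member $Z'$, choose $W$ and a chart of weight $e$ as in Lemma \ref{chart}, and cut $Z'$ by $F$. Repeat this with the new list. After $m+1$ rounds, the list is empty. By Lemma \ref{cut}, the members of all the lists together satisfy
\begin{equation}\label{step1}
\sum_{Z'}\deg_eZ'\leq(m+1)\deg_eZ.
\end{equation}
By construction, every subvariety of $Z$ lies in some $Z'$ and meets the open set $U$ chosen for $Z'$.

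\emph{Step 2: cutting in the space of jets.} Fix $Z'$, with its $W$ and its chart. Start with the subvariety $(Z'\cap U)\times\CC^{2w}$ of $J$. As long as some member is not contained in a ruled subvariety, cut it by the function in Proposition \ref{criterion} (2). This process terminates, since dimensions drop. Every member $Y$ of the final list lies in a ruled subvariety, and every lifted line over $Z'\cap U$ lies in some member.

Let $Y'$ be the closure of the image of $Y$ in $S$. Lemma \ref{cut} for $M^Q$ and (\ref{proj}) give
\begin{equation}\label{step2}
\sum_Y\deg_eY'\leq\sum_Y\deg_{M^Q}Y\leq\deg_{M^Q}(Z'\times\PP^{2w})\leq(2Q)^{3m}\deg_eZ'.
\end{equation}
We take for the $Z_i$ all the $Y'$, for all $Z'$. Since $(m+1)8^m\leq\nu^{2m}$, it follows from (\ref{step1}) and (\ref{step2}) that
\[
\sum_i\deg_\delta Z_i\leq(m+1)(2Q)^{3m}(e/\delta)^m\deg_\delta Z\leq\nu^{57m^2+25m}\deg_\delta Z.
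\]

\emph{Step 3: families.} Let $\cV$ be a family in $Z$. Choose $Z'$ containing $|\cV|$ such that $U$ meets $|\cV|$. In Harish-Chandra coordinates centred at a point of $X_\bH$, the domain $X_1\times X_2$ is open in a subspace $\fp_1\oplus\fp_2$. Let $\wt B$ be an irreducible component of the preimage of $B$ in $X_2$. It surjects onto $B$.

Each point $(x,u)$ of the irreducible analytic space $\Omega=(X_1\times\wt B)\times\fp_1$ defines a line $t\mapsto\pi(x+tu)$ in $|\cV|$. The initial velocities of these lines make up $\Theta(\cV)$. Taking $2$-jets gives a holomorphic map to $J$ from the dense, irreducible open subset of $\Omega$ where $\pi(x)\in U$. Its image lies in the union of the members of the final list, and hence in a single member $Y$. In particular, $|\cV|\subseteq Y'$.

Let $T$ be a ruled subvariety containing $Y$. By the Ax--Lindemann theorem, a line in $Z$ lies in a weakly special subvariety contained in $Z$. So the natural morphism $J\to T_S$ maps a dense open subset of $T$ into a countable union of closed sets $\Theta(\cV')$, with $\cV'$ a family in $Z$. Since $T$ is irreducible, it is mapped into one of them. For this $\cV'$, we have $Y'\subseteq|\cV'|$ and, by continuity, $\Theta(\cV)\subseteq\Theta(\cV')$.
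\end{proof}

\begin{proof}[Proof of Theorem \ref{bezout}]
Let $V$ be a maximal weakly special subvariety of $Z$. Among the families in $Z$ having $V$ as a member, choose $\cV$ with $\dim|\cV|$ as large as possible. Let $Z_i$ and $\cV'$ be as in Proposition \ref{cover}. By Lemma \ref{tangent} and the maximality of $V$, the family $\cV'$ also has $V$ as a member. The choice of $\cV$ now forces $|\cV|=Z_i$. Lemma \ref{fibre} gives
\[
\deg_\delta V\leq a^m\deg_\delta Z_i\leq\nu^{84m^2}\deg_\delta Z.
\]
If $V$ is non-facteur, then $X_2$ is a point and $V=Z_i$. This gives the bound for the sum.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemma \ref{separate}, Theorem \ref{bezout} applies with $\delta=a^{m+1}\deg Z$. Dividing by $\delta^k$, we obtain the bound
\[
\nu^{85m^2}a^{(m+1)(m-k)}(\deg Z)^{m-k+1}.
\]
Since $k\geq1$, we have $a^{(m+1)(m-k)}\leq\nu^{2m^2}$.
\end{proof}

\begin{cor}\label{anylevel}
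Theorem \ref{main} holds for every arithmetic subgroup $\Gamma$ of $\bG(\QQ)^+$, neat or not, with $3^{(\dim\bG)^2}\deg Z$ in place of $\deg Z$.
\end{cor}

\begin{proof}
The group $\Gamma$ preserves a lattice in the Lie algebra of $\bG$. So it has a subgroup of level $3$ and index $I\leq3^{(\dim\bG)^2}$. Let $Z'$ be a component of the preimage of $Z$ in the corresponding cover. Then $\deg Z'\leq I\deg Z$. Every maximal weakly special subvariety $V$ of $Z$ is the image of a maximal weakly special subvariety $V'$ of $Z'$, which is non-facteur if $V$ is, and $\deg V\leq\deg V'$.
\end{proof}

\section{Independence of the Shimura variety}

To prove Theorem \ref{absolute}, we bound the dimension of $\langle Z\rangle$ in terms of $\deg Z$. Write $X=\prod_iX^{(i)}$ as a product of irreducible domains, and write $\omega_X=\sum_i\omega_i$ accordingly. Let $n_i=\dim X^{(i)}$. Let $\cO_i(1)$ be the ample generator of the Picard group of the compact dual of $X^{(i)}$, and write the canonical bundle of this dual as $\cO_i(-r_i)$. By the classification, $(n_i,r_i)$ is one of
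\[
(bc,b+c),\quad\big(\tbinom b2,2b-2\big),\quad\big(\tbinom{b+1}2,b+1\big),\quad(b,b)\text{ with }b\geq3,\quad(16,12),\quad(27,18).
\]
In every case, $n_i\leq r_i^2/2$.

\subsection{Divisibility of degrees}

\begin{lem}\label{divisible}
Suppose that $\Gamma$ has level $\ell\geq3$. Then $6\int_C\omega_i\in r_i\ZZ$ for every curve $C\subseteq S$ and every $i$.
\end{lem}

\begin{proof}
Replace $C$ by its normalization. The images in $\Gamma$ of standard generators of $\pi_1(C)$ satisfy a relation $\prod_j[\alpha_j,\beta_j]\prod_j\gamma_j=1$. The local monodromies $\gamma_j$ are quasi-unipotent, and hence unipotent since $\Gamma$ is neat.

Let $\wt\bG\to\bG$ be the simply connected cover. The commutator lifts to a morphism $\bG\times\bG\to\wt\bG$, and unipotent elements have unique unipotent lifts. In this way, the left-hand side of the relation defines a central element $z\in\wt\bG(\QQ)$. We claim that $z^6=1$.

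The integer $\ell$ has a divisor $\ell_0$ that is either an odd prime $p$ or equal to $4$. In the second case, put $p=2$. We work over $\CC_p$, and we put $R=p^{-1/(p-1)}/|\ell_0|$. Then $R\geq p^{1/(p-1)}$, with strict inequality if $p\geq5$. For $\gamma\in\Gamma$, the matrix of $\log\gamma$ in a basis of $\Lambda$ has norm at most $|\ell_0|$. So $\gamma^s=\exp(s\log\gamma)$ is analytic on the disc $|s|<R$, with values in the group of integral matrices in $\bG(\CC_p)$. We obtain an analytic map
\[
z(s)=\prod_j[\alpha_j^s,\beta_j^s]\prod_j\gamma_j^s\in\wt\bG(\CC_p),\qquad z(0)=1,\quad z(1)=z.
\]

Fix a faithful representation of $\wt\bG$. The eigenvalues of $z(s)$ are units, because a power of each is a monomial in the eigenvalues of the image of $z(s)$ in $\bG$. Hence the $j$-th elementary symmetric function $c_j(s)$ of the eigenvalues of $z(s)-1$ is bounded by $1$ on the disc. It vanishes to order at least $j$ at $0$, so $|c_j(1)|\leq R^{-j}$. Every eigenvalue $\zeta$ of $z$ therefore satisfies $|\zeta-1|\leq1/R$. A root of unity with this property is $1$, unless $p\leq3$ and $\zeta^p=1$. This proves the claim.

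The monodromy of $C$ thus lifts to $\wt\bG(\CC)/\langle z\rangle$, with unipotent local monodromies, and this group acts on $\cO_i(-6)$. So $\cO_i(-6)$ defines a line bundle on $C$. Near a puncture with coordinate $\exp(2\pi\sqrt{-1}\,t)$ and local monodromy $\gamma_j$, let $\psi(t)\in X$ be a lift of $C\to S$. The map $\gamma_j^{-t}\psi(t)$ to $\check X$ extends over the puncture, by the nilpotent orbit theorem \cite{Sch}. Pulling back along these maps extends our line bundle to the smooth completion of $C$.

This construction commutes with tensor products, and for $\bG_\CC$-equivariant bundles it gives the canonical extension. Hence the $r_i$-th power of the extended line bundle has degree $6\int_C\omega_i$.
\end{proof}

\begin{lem}\label{dimension}
Suppose that $\Gamma$ has level $\ell\geq3$. Let $Z\subseteq S$ be a subvariety of dimension $m\geq1$ whose smooth locus has Zariski dense monodromy in $\bG$. Then each $d_i=\int_Z\omega_i\wedge\omega_X^{m-1}$ is a positive integer, and $n\leq18(\deg Z)^2$.
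\end{lem}

\begin{proof}
By Section \ref{bundles}, $d_i$ is an intersection number. The monodromy fixes no point of $X^{(i)}$, so a component of $\pi^{-1}(Z)$ has non-constant projection to $X^{(i)}$. Hence $d_i>0$.

Write $L$ as a difference of very ample line bundles on $\ov S$. Then $L^{m-1}\cdot\ov Z$ is represented by an integral combination of curves that meet $S$. By Lemma \ref{divisible}, $6d_i\geq r_i$. As $\sum_id_i=\deg Z$, we obtain $n\leq\frac12\sum_ir_i^2\leq18(\deg Z)^2$.
\end{proof}

\subsection{Proof of Theorem \ref{absolute}}
Put $d=\deg Z$. Let $(\bH,X_\bH)$ be the smallest subdatum containing an irreducible component $\wt Z$ of $\pi^{-1}(Z)$. By theorems of Andr\'e and Moonen (see \cite{And} and \cite[Sections 3.6--3.7]{Moo}), the connected algebraic monodromy group of the smooth locus of $Z$ maps onto a $\QQ$-factor $\bH_1$ of $\bH^\ad$, and $\wt Z\subseteq X_1\times\{x_2\}$ for the corresponding splitting. The image $Z_1$ of $\wt Z$ in $S_1=\Gamma_1\backslash X_1\subseteq S_\bH$ is Hodge generic in $S_\bH$. So $\iota:Z_1\to Z$ is finite and birational.

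The group $\Gamma_1$ has level $\ell$, as one sees from its action by conjugation on the lattice ${\rm Lie}(\bH_1)\cap{\rm End}(\Lambda)$. Hence Lemma \ref{dimension} applies to $Z_1\subseteq S_1$. Let $\omega_i$ and $d_i$ now refer to this pair, and let $\deg'$ denote the Baily--Borel degree on $S_1$. By invariance and (\ref{curv}), we have $\omega_X|_{X_1}=\sum_i\lambda_i\omega_i$ with $\lambda_i\geq1$. It follows that
\[
\deg'Z_1\leq d,\qquad\lambda_i\leq\lambda_id_i\leq d,\qquad2\dim S_1\leq(6d)^2.
\]

Let $V$ be a maximal weakly special subvariety of $Z$. Points have degree $1$ and are not non-facteur, so we assume that $k=\dim V\geq1$. Then $V$ is the image of a maximal weakly special subvariety $V_1$ of $Z_1$, and $\deg V\leq d^k\deg'V_1$. If $V$ is non-facteur, then so is $V_1$, because the product of $X_2$ with a subdatum of $X_1$ is a subdatum of $X$. Theorem \ref{main} for $Z_1\subseteq S_1$ therefore gives, in each dimension $k$, the bound $(6d)^{180m^2}d^{m+1}$. The sum of these bounds over $1\leq k\leq m$ is at most $(6d)^{200m^2}$.\qed

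\section{Weakly optimal subvarieties}

In this section, we prove Theorem \ref{optimal}. Implied constants are effective and depend only on $n$. We may assume that $n\geq2$ and $k\geq1$. Put $l=\dim\langle V\rangle$ and $\delta=a^{m+1}\deg Z$.

\subsection{An auxiliary variety}
Lemma \ref{chart}, applied to $V\subseteq S$, gives a chart of weight $O(1)$ such that $U$ meets $V$. Replacing $F$ by $F^\delta$, we may assume that its weight $e$ is a multiple of $\delta$, with $e\ll\delta$. Let $s=\pi(o)$ be a smooth point of $V\cap U$ lying on no other component of $Z\cap\langle V\rangle$, and apply Lemma \ref{frame} at $s$. This identifies the total space of $E^{\oplus(l+1)}$ over $U_\mu$ with $U_\mu\times\CC^r$, where $r=(l+1)N$. We put $M=L^e\boxtimes\cO(1)$.

Locally, this total space is $X\times\fg^{l+1}$, and we write ${\rm pr}$ for the projection to $\fg^{l+1}$. Let $\xi_j$ be the lift of $\mu\partial_j$ that is tangent to the fibres of ${\rm pr}$. By Lemma \ref{frame} (2), $\xi_j$ maps $R_b$ into $R_{b+O(1)}$.

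For $u=(u_0,\dots,u_l)\in\fg^{l+1}$, let $X_u\subseteq\check X$ be the algebraic set where these vector fields are linearly dependent. Let $Y_0$ be the locus of the pairs $(x,u)$ with $\pi(x)\in Z$ and $x\in X_u$. By Lemmas \ref{separate} and \ref{frame} (1), it is cut out in $U_\mu\times\CC^r$ by elements of $R_{q_0}$, with $q_0\ll1$.

Let $\wt V$ be the germ of $\pi^{-1}(V)$ at $o$. In Harish-Chandra coordinates centred at $o$, a component of $\pi^{-1}(\langle V\rangle)$ containing $\wt V$ is open in a linear subspace of dimension $l$. Let $u^*$ consist of the Euler field and a basis of this subspace, viewed as constant fields. Then $X_{u^*}\cap\fp$ is this subspace. So the germ at $(o,u^*)$ of the fibre of ${\rm pr}|_{Y_0}$ is $\widehat V=\wt V\times\{u^*\}$.

Apply Lemma \ref{hull} to the Zariski closure of $\widehat V$ in $Y_0$, with $C\ll1$ large enough for what follows. We obtain $q\ll1$ and a $q$-defined subvariety $T$. Let $T'\subseteq Z$ be the closure of its image in $S$. By Lemma \ref{cut} and (\ref{proj}),
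\[
\deg_eT'\leq\deg_{M^q}T\leq\deg_{M^q}(Z\times\PP^r)\ll e^m\deg Z.
\]
As $T'$ contains $V$, it follows that
\begin{equation}\label{degT}
\deg T'\ll e^{m-k}\deg Z\ll(\deg Z)^{m-k+1}.
\end{equation}

Let the functions $f_i$ span the space of elements of $R_{4(n+r)q}$ vanishing on $T$. The $(n-k+1)$-minors of the matrix $(\xi_jf_i)$ vanish on $\widehat V$, and they lie in $R_{Cq}$ for a suitable $C$ depending only on $n$. They therefore vanish on $T$. By Lemma \ref{reduced}, the fibre of ${\rm pr}|_T$ through a general point of $T$ has dimension at least $k$.

\subsection{Recovering $V$}
Let $\wt T$ be a local irreducible branch of $T$ at $(o,u^*)$ containing $\widehat V$. Its image in $X$ lies in an irreducible component of $\pi^{-1}(T')$. Let $(\bH,X_\bH)$ be the smallest subdatum containing this component, and let $T_\bH\subseteq S_\bH$ be the image of the component. Then $\iota(T_\bH)=T'$.

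Choose general points $(o_j,u^{(j)})$ of $\wt T$, tending to $(o,u^*)$, whose images in $T_\bH$ are very general. Let $A_j\subseteq X_\bH$ be the germ at $o_j$ of the fibre of ${\rm pr}|_{\wt T}$. Then $\dim A_j\geq k$. Moreover, $A_j\subseteq X_{u^{(j)}}$, so $\dim A_j^{\rm Zar}\leq l$ for large $j$, by semicontinuity of the fibre dimension.

The smallest weakly special subvariety of $S_\bH$ containing the image of $A_j$ contains a Hodge generic point. It is therefore a fibre of $\varphi$ for one of the finitely many splittings of $\bH^\ad$. Passing to a subsequence, we may assume that this splitting does not depend on $j$. By the Ax--Schanuel theorem, the Zariski closure of the image of $A_j$ has dimension at least $\dim X_1+k-l$. This is then a lower bound for the dimension of the general fibre of $\varphi|_{T_\bH}$, and hence for that of every component of every fibre.

The map $\wt T\to\fg^{l+1}\times X_2$ has fibre dimension at least $k$ at the points $(o_j,u^{(j)})$, and so also at $(o,u^*)$. Its fibre there is contained in the smooth $k$-dimensional germ $\widehat V$, so it equals $\widehat V$. In other words, $\wt V$ has constant projection to $X_2$.

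Consequently, some component $V'$ of a fibre of $\varphi|_{T_\bH}$ satisfies $V\subseteq\iota(V')\subseteq Z$. The defect of $\iota(V')$ is at most $\dim X_1-\dim V'\leq l-k$. Since $V$ is weakly optimal, $V=\iota(V')$. Lemma \ref{fibre} gives $\deg V\leq a^m\deg T'$, and Theorem \ref{optimal} follows from (\ref{degT}).\qed

\section{Optimality of the exponents}

When $k=m$, we have $V=Z$, and the exponent $1$ in Theorem \ref{main} is correct. The other cases are covered by the following examples.

\begin{prop}\label{sharp}
Let $1\leq k<m$ and let $S=Y(3)^{m+1}$. There exist $c>0$ and pairs $V\subset Z$ in $S$, with $\deg V$ arbitrarily large, such that $\dim Z=m$, $V$ is a non-facteur maximal special subvariety of $Z$ of dimension $k$, and $\deg V\geq c(\deg Z)^{m-k+1}$.
\end{prop}

\begin{proof}
Put $b=m-k+1$. For large $x$, choose distinct primes $p_1,\dots,p_b$ in $[x,2x]$. Let $V$ be the image in $S$ of the set of points $(\tau_1,\dots,\tau_k,p_1\tau_1,\dots,p_b\tau_1)$, with the $\tau_i$ in the upper half-plane. It is special, and it is non-facteur because no coordinate is constant on it. Since $\Gamma(3)$ surjects onto $\prod_i{\rm SL}_2({\mathbb F}_{p_i})$, the projection $V\to Y(3)^k$ has degree at least $\prod_i(p_i+1)$. Hence $\deg V\geq x^b$.

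Let $j_i$ be the $j$-invariant of the $i$-th coordinate, and put $f_i=\Phi_{p_i}(j_1,j_{k+i})$, where $\Phi_p$ is the modular polynomial. The $f_i$ vanish on $V$, and their common zero locus has dimension $k$. There are only countably many special subvarieties. So a very general linear combination $f$ of the $f_i$ vanishes on no special subvariety strictly containing $V$.

Let $Z$ be a component of $\{f=0\}$ containing $V$. Then $V$ is a maximal special subvariety of $Z$. As $f$ has degree at most $2x+1$ in each $j_i$, we have $\deg Z\ll_mx$.
\end{proof}

Theorem \ref{bezout} is also sharp on each individual Shimura variety, in the following sense.

\begin{cor}\label{weight}
Let $V\subsetneq S$ be weakly special, and let $\delta(V)$ be the least weight of a non-zero modular form vanishing on $V$. Then, up to positive constants depending only on $S$,
\[
\delta(V)\asymp\min_{V'}\,(\deg V')^{1/{\rm codim}\,V'},
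\]
where $V'$ runs over the weakly special subvarieties with $V\subseteq V'\subsetneq S$.
\end{cor}

\begin{proof}
Let $Z$ be the zero locus of a non-zero form of weight $\delta=\delta(V)$ vanishing on $V$. Let $V'$ be a maximal weakly special subvariety of $Z$ containing $V$. Theorem \ref{bezout} and Lemma \ref{cut} give $\deg V'\leq\nu^{85n^2}\delta^{{\rm codim}\,V'}\deg S$, which is the lower bound.

For the upper bound, embed $S^*$ in a projective space by a fixed power $L^b$. Let $V'$ be as in the statement and put $k=\dim V'$. By Chardin's bound \cite{Cha}, the Hilbert function of $\ov{V'}$ at $j$ is at most $b^k\deg V'\binom{j+k}k$. That of $S^*$ is at least $\binom{j+n}n$. The second number exceeds the first for some $j\ll(\deg V')^{1/(n-k)}$, and then a non-zero form of weight $bj$ vanishes on $V'$.
\end{proof}

\end{document}
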